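\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\usepackage[sc]{titlesec}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\tO}{\widetilde O}
\newcommand{\cG}{\mathcal G}

\title{Scaling functions of continuous satisfiability transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the probability of satisfiability converges inside a critical window of width $n^{-1/3}$ for a large class of random Boolean constraint satisfaction problems. Such a limit was known for 2-SAT. Our class contains NP-complete problems, among them $(2+p)$-SAT for every $p<2/5$ and 1-in-$k$ SAT for every $k\ge3$. The limit depends on the problem through only two numbers, obtained by counting small patterns among the clauses that the constraints imply. The dependence is real: the limits for $(2+p)$-SAT are pairwise distinct, even up to affine changes of the parameter. The proof compares formulae on $n$ and $n+1$ variables, and gives the rate of convergence $n^{-1/3}$ up to logarithmic factors.
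\end{abstract}

\tableofcontents

\section{Introduction}

An instance of a Boolean Constraint Satisfaction Problem (CSP) is a conjunction of constraints, each bearing on a few literals. In 2-SAT, the constraints are clauses such as $(x_1\lor\bar x_2)$. In $(2+p)$-SAT, a proportion $p$ of the clauses have three literals instead of two. In 1-in-$k$ SAT, each constraint asks that exactly one of $k$ literals be true. The first problem is solvable in linear time~\cite{APT}, while the other two are NP-complete for $p>0$ and $k\ge3$~\cite{Schaefer}. Precise definitions are given in Section~\ref{sec:def}.

When the constraints are drawn at random on $n$ variables, the probability of satisfiability falls from $1$ to $0$ within a narrow range of densities, the \emph{critical window}. Its limit inside the window, if there is one, is the \emph{scaling function}.

\bigskip

This paper establishes the scaling function for a class of CSP containing $(2+p)$-SAT with $p<2/5$ and 1-in-$k$ SAT, and identifies the quantities on which it depends. We review what is known and explain our choice of method before summarizing the results in Section~\ref{sec:results}.

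\subsection{Location of the threshold}

\paragraph{2-SAT.}
Chv\'atal and Reed~\cite{CR} and Goerdt~\cite{Goerdt} showed that random 2-SAT becomes unsatisfiable at one clause per variable.

\paragraph{NP-complete problems.}
Monasson, Zecchina, Kirkpatrick, Selman and Troyansky~\cite{MZKST} studied $(2+p)$-SAT in order to relate the order of a phase transition to computational hardness. They predicted a continuous transition for $p$ below a tricritical value close to $0.4$ (see also~\cite{BMW}). Achlioptas, Kirousis, Kranakis and Krizanc~\cite{AKKK} proved that for $p\le2/5$ the threshold is $1/(1-p)$, so that the 2-clauses alone determine its location. Achlioptas, Chtcherba, Istrate and Moore~\cite{ACIM} located the threshold of 1-in-$k$ SAT at $1/\binom k2$. Sharpness of the threshold for general Boolean constraints was investigated by Creignou and Daud\'e~\cite{CD}.

\subsection{Critical window and universality}

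\paragraph{2-SAT.}
Bollob\'as, Borgs, Chayes, Kim and Wilson~\cite{BBCKW} proved that the window consists of the formulae with $n+\mu n^{2/3}$ clauses, $\mu$ bounded. Dovgal, de Panafieu and Ravelomanana~\cite{DPR} counted the satisfiable formulae exactly. Assuming an expansion in powers of $n^{-1/3}$, they computed the scaling function numerically, and they raised the problem of deriving it. Very recently, Ravelomanana~\cite{Rav} proved that the limit exists and expressed it as a series of Airy integrals. This is the result closest to ours.

\paragraph{NP-complete problems.}
The experiments of~\cite{MZKST} gave approximately the same window exponent along the whole continuous part of the $(2+p)$-SAT transition. This suggests that these formulae belong to the universality class of 2-SAT. On the other hand, Deroulers and Monasson~\cite{DM} found, by methods of statistical physics, that the critical behavior of the unit-clause \emph{algorithm} varies with $p$ in this range. We know of no earlier proof that a scaling function exists for $(2+p)$-SAT with $p>0$, or for 1-in-$k$ SAT.

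\subsection{Discussion of possible approaches}

The analyses of~\cite{DPR,Rav} rest on the implication digraph, whose strongly connected components decide satisfiability. No comparable characterization is expected for an NP-complete problem. The thresholds in~\cite{AKKK,ACIM} are obtained from algorithms. Inside the window, these can fail on satisfiable formulae, so they only provide bounds.

We prove instead that the probabilities form a Cauchy sequence in $n$. The passage from $n$ to $n+1$ is computed by adding one variable, as in the cavity scheme of Aizenman, Sims and Starr~\cite{ASS}. It is expressed through the probability that one more constraint destroys all solutions, a quantity already central in~\cite{BBCKW}. The increment contains terms of order $1/n$, which are not summable. We show that they cancel, by an identity expressing that the new variable behaves like the old ones. What remains is of order $n^{-4/3}$ up to logarithms, provided that the backbone is small. We obtain this last property from a pair of difference inequalities, in the spirit of the differential inequalities of percolation theory~\cite{AB}. It is extended to higher correlations by fixing random variables, a perturbation studied for 2-SAT and 3-SAT in~\cite{BOS}.

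\subsection{Our results}\label{sec:results}

\paragraph{Scaling function.}
A random CSP is described by a vector $\alpha$ giving the density of each type of constraint. The 2-clauses implied by a constraint form a graph on its literals. We normalize $\alpha$ so that these graphs have on average one edge per variable. Let $f$, $t$ and $\ell$ be the average numbers, per variable, of pairs of adjacent edges, of triangles, and of minimal implied 3-clauses, all counted within single constraints. Set
\[
 V=1+f,\qquad \lambda=\ell/V,\qquad \tau=t/V .
\]
Suppose that $\alpha$ satisfies an explicit one-variable inequality, which we call \emph{tameness} (Definition~\ref{def:tame}). Theorems~\ref{th:limit} and~\ref{th:universal} state that
\[
 \PP\Big(\text{the formula with densities }\big(1+\mu V^{2/3}n^{-1/3}\big)\alpha\text{ is satisfiable}\Big)
 =\Phi(\mu;\lambda,\tau)+O\big(n^{-1/3}(\log n)^C\big),
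\]
where $\Phi$ does not otherwise depend on the CSP. It is continuous in $\mu$ and decreases from $1$ to $0$. For 2-SAT, the error term agrees up to logarithms with the first correction assumed in~\cite{DPR}. With high probability, a satisfiable formula in the window has at most $n^{2/3}(\log n)^C$ frozen variables (Proposition~\ref{pr:backbone}).

\paragraph{Universality classes.}
Neither $\lambda$ nor $\tau$ can be dropped (Theorem~\ref{th:shape}). For $(2+p)$-SAT we have $\lambda=p/(1-p)$ and $\tau=0$. All values $p<2/5$ give the window exponent of 2-SAT, but no two of them give the same curve, however the axis is shifted and stretched. In contrast, $n$ random 4-clauses can be added to a critical 2-SAT formula without changing its scaling function.

We do not treat $p\ge2/5$, and we do not obtain a closed form for $\Phi$ when $(\lambda,\tau)\ne(0,0)$.

\subsection*{Outline of the paper}

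Section~\ref{sec:constraints} defines the random formulae and proves two deterministic lemmas on constraints. Section~\ref{sec:backbone} bounds the backbone and the higher correlations of the solution set. The main theorems are stated and proved in Section~\ref{sec:scaling}, and applied to specific problems in Section~\ref{sec:examples}.

\section{Constraints and conflicts}\label{sec:constraints}

\subsection{Definitions and notation}\label{sec:def}

\begin{definition}
A \emph{relation} of arity $k(R)$ is a set $R\subset\{0,1\}^{k(R)}$. An \emph{implicate} of $R$ is a clause satisfied by every element of $R$. It is \emph{prime} if no proper subclause is an implicate. The relation is \emph{flexible} if it is nonempty, has no implicate of size one, and does not force two literals of distinct variables to be equal.
\end{definition}

These two exclusions are familiar from the study of sharp thresholds~\cite{CD}. The prime implicates of size two of a flexible relation are the \emph{edges} of a graph on its literals. A \emph{fork} is an unordered pair of edges with a common literal, so a triangle contains three forks. By flexibility, a fork involves three distinct variables. We write $e(R)$, $f(R)$, $t(R)$ and $\ell(R)$ for the numbers of edges, forks, triangles and prime implicates of size three, and we set $u(R)=(f(R),t(R),\ell(R))$.

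\begin{definition}
Fix a finite list of flexible relations, of arities between $2$ and $k$, and let $\beta=(\beta_R)$ be a vector of nonnegative densities. The random formula $F_n(\beta)$ on $n$ variables contains, for each $R$, a Poisson number of constraints with mean $\beta_Rn$. Each is obtained by applying $R$ to a uniformly random tuple of literals on distinct variables. All choices are independent. We denote by $P_n(\beta)$ the probability that $F_n(\beta)$ is satisfiable.
\end{definition}

The counts extend linearly to density vectors, for instance $e(\beta)=\sum_R\beta_Re(R)$.

For $0\le b\le1/2$, give each coordinate of $R$ other than the $i$th the value $0$ with probability $b$, the value $1$ with probability $b$, and no value otherwise, independently. Let $\Gamma_{R,i}(b)$ be the probability that this partial assignment is incompatible with at least one value of the $i$th coordinate. Then
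\[
 \Gamma_\beta(b)=\sum_R\beta_R\sum_i\Gamma_{R,i}(b)
\]
is a polynomial of the form $2e(\beta)b+O(b^2)$.

\begin{definition}\label{def:tame}
A density vector $\alpha$ is \emph{tame} if $e(\alpha)=1$, the coefficient of $b^2$ in $\Gamma_\alpha$ is less than $2$, and
\[
 \Gamma_\alpha(b)<-\log(1-2b)\qquad\text{for }0<b<1/2 .
\]
We then set $V=1+f(\alpha)$, and call $\lambda=\ell(\alpha)/V$ and $\tau=t(\alpha)/V$ the \emph{invariants} of $\alpha$.
\end{definition}

For mixtures of clauses, this is the condition under which the unit-clause algorithm stays subcritical, as in~\cite{AKKK}. Tame vectors form a convex set. By compactness, on any segment $\mathcal A$ of tame vectors there are constants $c,C>0$ such that
\begin{equation}\label{eq:tame}
 2b-1+\exp(-\Gamma_\alpha(b))\ge cb^2,\qquad cb\le\Gamma_\alpha(b)\le Cb\qquad(0\le b\le 1/2).
\end{equation}

\begin{definition}
Let $S\subset\{0,1\}^n$ be nonempty. A variable is \emph{frozen} if it is constant on $S$. The frozen variables form the \emph{backbone}. We denote their number by $Z(S)$ and set $b(S)=Z(S)/(2n)$.

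A \emph{conflict} is a set of literals on distinct variables that are never all true in an element of $S$. Let $\chi_r(S)$ be the probability that $r$ independent uniform literals form a minimal conflict of size $r$, so that $\chi_1=b$. All these quantities are $0$ when $S$ is empty. For a formula, they refer to its set of solutions.

Given a set $X$ of variables, an \emph{arm} is a literal belonging to a minimal conflict contained in $X$. A variable of $X$ is \emph{active} if one of its literals is an arm.
\end{definition}

The projection of $S$ on $X$ consists of the assignments that contain no minimal conflict. Hence a variable is active exactly when this projection depends on it. If $A$ is a set of literals, $S\cap A$ denotes the set of elements of $S$ that make them all true.

\paragraph{Conventions.}
We fix a segment $\mathcal A$ of tame vectors and a constant $M\ge2$. The formula $F_n(\beta)$ is \emph{admissible with gap} $\gamma\in[n^{-1/3},1/2]$ if, coordinatewise,
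\[
 M^{-1}\alpha\le\beta\le(1-\gamma+Mn^{-1/3})\alpha\qquad\text{for some }\alpha\in\mathcal A .
\]
When no gap is mentioned, it is $n^{-1/3}$. All estimates are uniform over admissible formulae, for $n$ large. The positive constants $c,C$ may depend on $\mathcal A$ and $M$. Since $M$ is arbitrary, we increase it when needed without comment.

The notation $\tO$ hides a power of $\log n$. A quantity is \emph{negligible} if it is smaller than every power of $1/n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. A \emph{pin} is a uniformly random unit clause.

\subsection{Structural properties of flexible constraints}

We first describe what happens when a variable is eliminated.

\begin{lemma}\label{le:star}
Let $R_1,\dots,R_D$ be flexible constraints that share a variable $x$ and are otherwise on disjoint variables. Then $R^*=\exists x\,(R_1\land\dots\land R_D)$ is flexible. Its edges, forks, triangles and prime implicates of size three are the following.
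\begin{enumerate}
\item Those of a single $R_i$ that avoid $x$.
\item The edges $a\lor a'$, where $x\lor a$ and $\bar x\lor a'$ are edges of two different constraints.
\item Those obtained from a fork, triangle or prime implicate of size three of some $R_i$, containing a literal $y\in\{x,\bar x\}$, by substituting $a$ for $y$, where $\bar y\lor a$ is an edge of another constraint.
\item The forks $\{a\lor a',a\lor a''\}$, where $y\lor a$, $\bar y\lor a'$ and $\bar y\lor a''$ are edges of three different constraints and $y\in\{x,\bar x\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write a clause avoiding $x$ as $A_1\lor\dots\lor A_D$, with $A_i$ on the variables of $R_i$. Once $x$ is fixed, the constraints are satisfiable and independent. So the clause is an implicate of $R^*$ if and only if, for each value of $x$, some $R_i$ implies $A_i$ under that value. The minimal such clauses are the prime implicates of the $R_i$ that avoid $x$, and the clauses $A\lor A'$ where $x\lor A$ and $\bar x\lor A'$ are prime implicates of two different constraints. This settles the edges and the implicates of size three.

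By flexibility, each $R_i$ has at most one edge between $x$ and any other given variable. Hence $R^*$ is flexible, and the edges of item~2 form a bipartite graph. Sorting forks and triangles by the number of constraints they meet gives the list. In particular, no triangle meets three constraints.
\end{proof}

Next, we decide when a constraint destroys all solutions. Write $[a]$ for the indicator that $\{a\}$ is a conflict, and $[aa']$ for the indicator that $\{a,a'\}$ is a minimal conflict.

\begin{lemma}\label{le:three}
Let $S$ be nonempty and let $R$ be a flexible constraint on a set $X$ of variables. Suppose that at most two variables of $X$ are active, or that three are active and each has only one arm. Then the indicator that no element of $S$ satisfies $R$ equals
\begin{multline}\label{eq:three}
 \sum_{\text{edges }a_1\lor a_2}[a_1][a_2]
 +\sum_{\text{forks }\{a_1\lor a_2,\,a_1\lor a_3\}}[a_1]\big([a_2a_3]-[a_2][a_3]\big)\\
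 +\sum_{\text{triangles}}\big([a_1][a_2][a_3]+[a_1a_2][a_2a_3][a_1a_3]\big)
 +\sum_{\text{prime }a_1\lor a_2\lor a_3}[a_1][a_2][a_3].
\end{multline}
\end{lemma}

\begin{proof}
If some variable has two arms, then exactly two variables are active and the projection of $S$ is an equality between two literals. Both quantities vanish, the first by flexibility.

Otherwise there are at most three arms, on distinct variables, and only implicates made of arms contribute to~\eqref{eq:three}. These implicates determine the minimal sets of arms that a solution of $R$ can make true. No element of $S$ satisfies $R$ if and only if each of these sets is a conflict. There are five cases.

With no such implicate, the minimal set is empty and both quantities vanish. With a single edge, or a prime implicate of size three, the minimal sets are singletons and the indicator is $[a_1][a_2]$ or $[a_1][a_2][a_3]$. With a single fork, they are $\{a_1\}$ and $\{a_2,a_3\}$, and the indicator is $[a_1]([a_2]+[a_3]-[a_2][a_3]+[a_2a_3])$. With a triangle, they are the three pairs. The indicator is then $1$ if at least two of the $[a_i]$ equal $1$, it is $[a_2a_3]$ if only $[a_1]$ does, and it is $[a_1a_2][a_2a_3][a_1a_3]$ if none does. Each case agrees with~\eqref{eq:three}.
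\end{proof}

\section{Backbone and conflicts near the threshold}\label{sec:backbone}

The aim of this section is to show that, inside the window, each active variable costs a factor $\tO(n^{-1/3})$ in probability.

\subsection{Adding a variable}

Let $F$ be admissible with gap $\gamma$, together with a Poisson number of pins of mean $hn$, where $h\le n^{-1/2}$ up to a constant factor. Its \emph{extension} $F^+$ has one more variable $x$, and the same intensity of constraints per tuple and of pins per literal. Thus $x$ receives a Poisson number of pins of mean $h$. It also occupies each position of each $R$ in a Poisson number of constraints of mean $\beta_Rn/(n-k(R)+1)$. These constraints $C_1,\dots,C_D$ form the \emph{star} of $x$. The variables of $F^+$ are exchangeable.

Let $S$ be the solution set of $F$, and let $S_0,S_1\subset S$ consist of the solutions that extend to $F^+$ with $x=0$ and $x=1$ respectively. A constraint of the star \emph{visibly excludes} a value of $x$ if it cannot be satisfied when $x$ takes this value and the frozen variables of $S$ take theirs. For $S\ne\emptyset$, define
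\begin{align*}
 \xi&=\PP\big(x\text{ has no pin, and }S_v=\emptyset\text{ for some }v\text{ that no constraint visibly excludes}\mid F\big),\\
 I&=\EE\big(\mathbf 1\{\text{exactly one of }S_0,S_1\text{ is empty}\}\,(b(S_0\cup S_1)-b(S))\mid F\big).
\end{align*}
For an integer $K\ge2$, set
\[
 G(F)=\EE Z^K,\qquad H(F)=\EE\big[(1-2b)Z^K\big].
\]
Any expression multiplied by $Z^K$ is read as $0$ when $Z=0$.

\begin{lemma}\label{le:step}
With constants that do not depend on $K$,
\begin{align}
 H(F^+)-H(F)&\ge\EE\Big[\Big(cb(b+\gamma)-\xi-h-\frac C{n\gamma}\Big)Z^K\Big],\label{eq:H}\\
 G(F^+)-G(F)&\ge\EE\Big[\Big(\frac{KI}b-Cb^2-\xi-h\Big)Z^K\Big].\label{eq:G}
\end{align}
\end{lemma}

\begin{proof}
By exchangeability, $H(F^+)=\EE[\mathbf 1\{x\text{ is not frozen}\}Z(F^+)^K]$. If $S_0$ and $S_1$ are both nonempty, then $x$ is not frozen and $Z(F^+)\ge Z(F)$. Therefore
\[
 H(F^+)-H(F)\ge\EE[(2b-\pi)Z^K],\qquad\text{where }\pi=\PP(S_0=\emptyset\text{ or }S_1=\emptyset\mid F).
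\]
The number of constraints that visibly exclude some value is Poisson with mean $\Gamma_\beta(b)+O(1/n)$. Hence $\pi\le1-\exp(-\Gamma_\beta(b))+\xi+h+O(1/n)$. Admissibility gives
\[
 \exp(-\Gamma_\beta)\ge\exp(-\Gamma_\alpha)\big(1+(\gamma-Mn^{-1/3})\Gamma_\alpha\big).
\]
If $\gamma\ge2Mn^{-1/3}$, then~\eqref{eq:tame} shows that $2b-1+\exp(-\Gamma_\beta(b))$ is at least $cb(b+\gamma)$. Otherwise it is at least $cb^2-Cn^{-1/3}b\ge c'b(b+\gamma)-C'/(n\gamma)$. This proves~\eqref{eq:H}.

If $S_0\cup S_1$ is nonempty, then $Z(F^+)\ge Z(S_0\cup S_1)\ge Z(S)$. By convexity of $z\mapsto z^K$,
\[
 G(F^+)-G(F)\ge\EE[(KI/b-\pi')Z^K],\qquad\text{where }\pi'=\PP(S_0=S_1=\emptyset\mid F).
\]
By flexibility, both values of $x$ can be visibly excluded only if two positions of the star hold frozen variables. So $\pi'\le Cb^2+\xi+h$, which proves~\eqref{eq:G}.
\end{proof}

The term $\xi$ is the only one that depends on more than the backbone. It is controlled by $I$, which appears in~\eqref{eq:G} with the large factor $K$.

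\begin{lemma}\label{le:xi}
If $b>0$, then $I/b\ge c\chi_2$ and $\xi\le(\log n)^C\,I/b+1/n$.
\end{lemma}

\begin{proof}
View $C_1,C_2,\dots$ as an independent identically distributed sequence, and $D$ as an independent Poisson variable. Its mean lies between two positive constants. Let $S^{(j)}$ be the set of elements of $S$ that satisfy $C_1,\dots,C_j$ with $x=1$. For independent uniform literals $L_1,L_2,\dots$, put
\[
 S^{(j,i)}=S^{(j)}\cap\{L_1,\dots,L_i\},\qquad \rho_{j,i}=\EE\big[(b(S^{(j,i)})-b(S))^+\mid F\big].
\]

\noindent\textbf{Upper bound on $\xi$.}
Suppose that $S^{(j)}\neq\emptyset=S^{(j+1)}$ and that $C_{j+1}$ does not visibly exclude $1$. Some assignment of the other variables of $C_{j+1}$ then satisfies it with $x=1$ and agrees with the frozen values of $S$. Impose these values on $S^{(j)}$ one at a time. At some step the set becomes empty. The literal imposed at that step is frozen to false in the current set, but not in $S$. Summing over the boundedly many choices of the step and of the signs, and using the symmetry between the two values of $x$, we get
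\begin{equation}\label{eq:xiup}
 \xi\le C\sum_{j\ge0}\sum_{i\le k}\PP(D>j)\,\rho_{j,i}.
\end{equation}

\noindent\textbf{Lower bound on $I$.}
Fix $j\ge0$ and $i\le k$. Some relation with an edge has density at least $c$. With probability at least $c$, a constraint of the star is of this type, with $x$ at a given end of this edge and with a prescribed sign. It then implies $\bar x\lor L$, or $x\lor L$, as we choose, where $L$ is a uniform literal.

Consider the following event. The variable $x$ has no pin and $D=j+i+1$. The constraints $C_{j+1},\dots,C_{j+i}$ imply $\bar x\lor L_1,\dots,\bar x\lor L_i$ in the way just described. Finally, $C_D$ implies $x\lor L$, where $L$ is frozen to false in $S$. This last condition on $L$ has probability $b$. On this event, $S_0=\emptyset$ and $S_1\subset S^{(j,i)}$.

If $S^{(j,i)}$ is nonempty, pick an element $\sigma$ in it. By flexibility, each $C_{j+r}$ with $r\le i$ has a solution in which $x=1$ and $L_r$ is true, and $C_D$ has one in which $x=1$ and $L$ is false. The signs at the remaining positions are still uniform. With probability at least $2^{-k(k+1)}$, they make $\sigma$ agree with these solutions. Then $S_1\ne\emptyset$, so $b(S_1)\ge b(S^{(j,i)})$. Consequently
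\begin{equation}\label{eq:Ilow}
 I\ge c\,\PP(D=j+i+1)\,b\,\rho_{j,i}.
\end{equation}

The first claim follows since $\rho_{0,1}\ge\chi_2$. For the second, the terms $j>\log n$ of~\eqref{eq:xiup} have a negligible sum. For the other terms, use~\eqref{eq:Ilow} and $\PP(D>j)\le C(j+1)^k\,\PP(D=j+i+1)$.
\end{proof}

\subsection{Size of the backbone}

If the backbone were large, the last two lemmas would force its high moments to grow too quickly as variables are added.

\begin{proposition}\label{pr:backbone}
Add $j\le\sqrt n$ independent pins to an admissible formula with gap $\gamma$. Then, w.o.p.,
\[
 b=\tO\Big(\frac1{n\gamma^2}+\frac j{n\gamma}\Big).
\]
\end{proposition}

\begin{proof}
A Poisson variable of mean $j$ equals $j$ with probability at least $c/\sqrt n$. So we may instead add a Poisson number of pins of mean $hn$, with $h=j/n$.

Call the resulting formula $F^{(n)}$, and let $F^{(m+1)}$ be the extension of $F^{(m)}$ for $n\le m<n+N$, where $N=\lfloor c_0\gamma n\rfloor$. Along this sequence, the densities are multiplied by at most $1+Cc_0\gamma$. If $c_0$ is small, all these formulae are admissible with a gap comparable to $\gamma$.

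Let $L\ge\log n$ be a power of $\log n$ that bounds the factor in Lemma~\ref{le:xi} for all of them. Set
\[
 K=\lceil L\log n\rceil,\qquad\theta=\frac{3K\log n}N,\qquad
 \langle X\rangle=\sum_{m=n}^{n+N-1}\exp(-\theta(m-n))\;\EE\big[XZ^K\big](F^{(m)}).
\]
If $G(F^{(n)})\le1$, Markov's inequality gives $Z\le1$ w.o.p.\ and we are done. So we assume $\langle1\rangle\ge1$.

We have $0\le H\le G\le(2n)^K$. By summation by parts, the weighted sum of the increments of $H$, or of $G$, is at most
\[
 2\theta\langle1\rangle+n^{-2K}(2n)^K\le3\theta\langle1\rangle .
\]
Since $1/(n\gamma)\le\theta$, summing~\eqref{eq:H} and~\eqref{eq:G} with these weights yields
\begin{align*}
 c\langle b(b+\gamma)\rangle&\le\langle\xi\rangle+C(h+\theta)\langle1\rangle,\\
 K\langle I/b\rangle&\le C\langle b^2\rangle+\langle\xi\rangle+C(h+\theta)\langle1\rangle .
\end{align*}
Lemma~\ref{le:xi} gives $\langle\xi\rangle\le L\langle I/b\rangle+\langle1\rangle/n$. As $L/K\to0$, the second inequality implies
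\[
 \langle\xi\rangle\le o(1)\langle b^2\rangle+C(h+\theta)\langle1\rangle .
\]
Substituting in the first, we obtain $\langle Z\rangle\le y\langle1\rangle$ with $y=Cn(h+\theta)/\gamma$.

Now $Z^K\le(2y)^K+Z^{K+1}/(2y)$, so $\langle1\rangle\le N(2y)^K+\langle1\rangle/2$. Therefore $G(F^{(n)})\le2N(2y)^K$. By Markov's inequality, $\PP(Z>4y)\le2N2^{-K}$, which is negligible.
\end{proof}

\subsection{Larger conflicts}

Let $F$ be admissible with gap $\gamma$. Since $n\gamma^3\ge1$, Proposition~\ref{pr:backbone} allows us to choose
\[
 q=(\log n)^{C_1}(n\gamma)^{-1/2}
\]
such that $b\le q$ w.o.p.\ after adding any number $j\le(n\gamma)^{1/2}$ of pins. For the default gap, $q=\tO(n^{-1/3})$. Set $J=\lfloor1/(16q)\rfloor$.

\begin{lemma}\label{le:chi}
For $1\le r\le4$ and $j\le(5-r)J$, the formula $F$ with $j$ pins satisfies $\chi_r\le Cq^r$ w.o.p.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=1$ being the definition of $q$. Let $S\ne\emptyset$ be the solution set of the pinned formula. Take further pins $\Lambda=\{L_1,\dots,L_J\}$ and a set $A$ of $r-1$ independent uniform literals. Let $E_i$ be the event that $A\cup\{L_i\}$ is a minimal conflict of $S$ of size $r$. Given $S$, it has probability $\chi_r(S)$.

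Let $E_i'\subset E_i$ be the event that, in addition, no other $E_{i'}$ occurs and $S\cap A'\cap\Lambda\ne\emptyset$ for every proper subset $A'$ of $A$. These events are disjoint. On each of them, $A$ is a minimal conflict of $S\cap\Lambda$.

On $E_i$, the sets $S\cap A$ and $S\cap A'\cap\{L_i\}$ are nonempty. The event $E_{i'}$ requires $L_{i'}$ to be frozen to false in $S\cap A$. Likewise, when the other pins are imposed on $S\cap A'\cap\{L_i\}$ one by one, each empties the current set with probability equal to the value of $b$ for that set. All these sets are solution sets of $F$ with at most $4J+4$ pins. So they all satisfy $b\le q$, outside an event of negligible probability. By Markov's inequality, the conditional probability of this event given $S$ is also negligible w.o.p.

There are at most seven sets $A'$, and $8Jq\le1/2$. Hence, w.o.p.\ and up to a negligible term,
\[
 \EE[\chi_{r-1}(S\cap\Lambda)\mid S]\ge\sum_i\PP(E_i'\mid S)\ge\tfrac12J\chi_r(S).
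\]
By the induction hypothesis, the left-hand side is at most $Cq^{r-1}$ w.o.p.
\end{proof}

\begin{lemma}\label{le:active}
Let $X$ be a uniformly random set of $r$ variables, and let $d\le4$. The probability that $F$ is satisfiable and at least $d$ variables of $X$ are active is at most $C^rq^d$.
\end{lemma}

\begin{proof}
We may assume $r\le\log^2n$, since otherwise the bound is trivial. At the cost of a factor $2$, we may draw the variables independently.

If $d$ variables are active, we can choose minimal conflicts $A_1,\dots,A_s$ and nonempty subsets $N_i\subset A_i$, with $\sum|N_i|=d$, such that the variables of $N_i$ do not occur in $A_1,\dots,A_{i-1}$. Then $N_i$ is a minimal conflict of the nonempty set $S\cap(A_i\setminus N_i)$.

There are at most $C^r$ choices for the positions and signs of these sets. Fix one, and reveal the variables in the order $A_1\setminus N_1$, $N_1$, $A_2\setminus N_2$, $N_2$, and so on. The literals of $A_i\setminus N_i$ act as at most $r$ pins. By Lemma~\ref{le:chi}, the condition on $N_i$ has conditional probability at most $Cq^{|N_i|}$, outside an event of negligible probability. It remains to multiply these bounds.
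\end{proof}

We shall apply this lemma with $r$ random and dominated by a constant multiple of $1+D$, where $D$ is Poisson of bounded mean. We call such a size \emph{light}. Since $\EE C^r=O(1)$, the bound becomes $O(q^d)$, even with a weight polynomial in $r$.

When a light number of variables is drawn for several independent constraints, a repetition is called a \emph{coincidence}. There is exactly one coincidence with probability $O(1/n)$, and more than one with probability $O(n^{-2})$.

\begin{lemma}\label{le:twoarms}
Let $X=\{y,z,w\}$ consist of three random variables of an admissible formula. The probability that the formula is satisfiable, all three are active, and $y$ has two arms is $\tO(n^{-4/3})$.
\end{lemma}

\begin{proof}
Delete $y$ and its star. The remaining formula is admissible. Let $S^-$ be its solution set and $Y$ the set of other variables of the star. The projection of $S$ on $X$ is determined by the star and by the projection of $S^-$ on $X'=Y\cup\{z,w\}$. The set $X'$ is random, of light size, and independent of $S^-$. If $z\notin Y$, then $z$ must be active in $X'$ for $S^-$, and the same holds for $w$.

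Suppose first that there is no coincidence in $X'$. If at most one variable of $Y$ were active for $S^-$, eliminating the others would reduce the star to a single 2-clause, or to no constraint at all, by flexibility. One value of $y$ would then be at least as good as the other, and $y$ would have at most one arm. So four variables of $X'$ are active, which has probability $O(q^4)$.

With exactly one coincidence, one of $z,w$ lies outside $Y$ and is active. This has probability $O(q/n)$. The remaining cases have probability $O(n^{-2})$.
\end{proof}

\section{The scaling function}\label{sec:scaling}

\subsection{The main expansion}

A \emph{gadget} $\cG$ is a random conjunction of flexible constraints, of light total size and independent of $F$. Some of its constraints may share one new variable $x$, which is existentially quantified. Their other literals are drawn uniformly among those of $F$, independently for each constraint.

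We define $e(\cG)$ and $u(\cG)$ from the relation obtained when there is no coincidence. By Lemma~\ref{le:star} this relation is flexible. The counts add up over conjuncts that share no variable. Let
\[
 \kappa(\cG)=\PP(F\text{ is satisfiable and }F\land\cG\text{ is not}).
\]
Let $a_1,a_2,a_3$ be uniform literals on distinct variables, and let the brackets vanish when $F$ is unsatisfiable. Define $B=\EE\big([a_1][a_2]\big)$, which is the value of $\kappa$ for a 2-clause, and $Q=(Q_f,Q_t,Q_\ell)$, where
\[
 Q_f=\EE\Big([a_1]\big([a_2a_3]-[a_2][a_3]\big)\Big),\qquad
 Q_\ell=\EE\big([a_1][a_2][a_3]\big),\qquad
 Q_t=Q_\ell+\EE\big([a_1a_2][a_2a_3][a_1a_3]\big).
\]
By Lemma~\ref{le:active}, $B=\tO(n^{-2/3})$ and $Q=\tO(n^{-1})$. With gap $\gamma$, that lemma and Proposition~\ref{pr:backbone} give
\begin{equation}\label{eq:Qgap}
 0\le Q_t=\tO\big((n\gamma)^{-3/2}\big),\qquad 0\le Q_\ell\le\EE b^3=\tO\big((n\gamma^2)^{-3}\big).
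\end{equation}

\begin{proposition}\label{pr:expansion}
For an admissible formula $F$ and a gadget $\cG$,
\[
 \kappa(\cG)=\EE e(\cG)\,B+\EE u(\cG)\cdot Q+\tO(n^{-4/3}).
\]
\end{proposition}

\begin{proof}
With exactly one coincidence, the gadget is still satisfiable by flexibility. It can then destroy all solutions only if one of its variables is active, which contributes $O(q/n)$. Several coincidences contribute $O(n^{-2})$. Conditioning on the absence of coincidences changes the expected counts by $O(1/n)$.

So we may apply the gadget to distinct variables. By Lemmas~\ref{le:active} and~\ref{le:twoarms}, the hypothesis of Lemma~\ref{le:three} fails on a satisfiable formula with probability $\tO(n^{-4/3})$, even with a weight polynomial in the size of the gadget. The expectation of~\eqref{eq:three} is the announced main term.
\end{proof}

Two consequences will be used repeatedly. First, $\partial P_n/\partial\beta_R=-n\kappa(R)$ because the numbers of constraints are Poisson. Along a smooth path of admissible vectors with bounded speed, this gives
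\begin{equation}\label{eq:russo}
 \frac d{ds}P_n(\beta_s)=-n\big(e(\dot\beta_s)B+u(\dot\beta_s)\cdot Q\big)+\tO(n^{-1/3}).
\end{equation}
Second, the value of $B$ for $F\land\cG$ is $\kappa(\cG\land(a_1\lor a_2))-\kappa(\cG)$. Since the counts add up,
\begin{equation}\label{eq:stable}
 B(F\land\cG)=B(F)+\tO(n^{-4/3}).
\end{equation}

For an admissible vector $\beta$, write $e=e(\beta)=1+\varepsilon$ and $u=u(\beta)$. Set $u_0=(1,0,0)$ and
\[
 W=(u+u_0)\cdot Q .
\]
The next identity is the source of all the cancellations.

\begin{proposition}\label{pr:ward}
For an admissible formula, $\ \varepsilon B+\frac32W=\tO\big(n^{-4/3}+|\varepsilon|/n\big)$.
\end{proposition}

\begin{proof}
Let $F^+$ be the extension of $F$, without pins, and let $\cG$ be the star of the new variable $x$. We compute $B(F^+)$ in two ways. By exchangeability, the test clause may be placed on any two variables. If it avoids $x$, then~\eqref{eq:stable} gives $B(F^+)=B+\tO(n^{-4/3})$.

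If it is $x\lor a$, then $B(F^+)=\kappa(\cG')-\kappa(\cG)$, where $\cG'$ is the star with this additional constraint. We count the new patterns with Lemma~\ref{le:star}, omitting terms $O(1/n)$.

The expected number of edges of $\cG$ containing $x$ is $e$, and so is the expected number containing $\bar x$. Indeed, an edge of $R$ has two ends, and the sign is right with probability $1/2$. Similarly, the expected numbers of forks, triangles and prime implicates of size three containing $\bar x$ form the vector $\frac32u$. As the constraints form a Poisson process, expectations over tuples of different constraints factorize.

Item~2 of the lemma therefore gives $e$ new edges, and item~3 gives $\frac32u$ new patterns. Item~4 gives $e^2/2$ new forks with $a$ as common literal, and $e^2$ other new forks. By Proposition~\ref{pr:expansion},
\[
 B(F^+)=eB+\tfrac32\big(u+e^2u_0\big)\cdot Q+\tO(n^{-4/3}).
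\]
Comparing the two expressions proves the claim.
\end{proof}

\begin{proposition}\label{pr:size}
For an admissible vector $\beta$,
\[
 P_{n+1}(\beta)-P_n(\beta)=-\tfrac13\varepsilon B+\tO\big(n^{-4/3}+\varepsilon^2n^{-2/3}\big).
\]
\end{proposition}

\begin{proof}
Let $F$ be the restriction of $F_{n+1}(\beta)$ to the first $n$ variables. It contains on average $\beta_R(n+1-k(R))$ constraints of type $R$. We recover $F_{n+1}(\beta)$ by adding a star $\cG_1$, in which $x$ occupies each position of $R$ in a Poisson number of constraints of mean $\beta_R$. We obtain $F_n(\beta)$ by adding a gadget $\cG_2$ made of a Poisson number of constraints of each type $R$, of mean $(k(R)-1)\beta_R$. Thus
\[
 P_{n+1}(\beta)-P_n(\beta)=\kappa(\cG_2)-\kappa(\cG_1).
\]
Counting as in the previous proof, we find
\begin{align*}
 \EE e(\cG_1)&=\sum_R\beta_R(k(R)-2)e(R)+e^2,&
 \EE u(\cG_1)&=\sum_R\beta_R(k(R)-3)u(R)+3eu+e^3u_0,\\
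 \EE e(\cG_2)&=\sum_R\beta_R(k(R)-1)e(R),&
 \EE u(\cG_2)&=\sum_R\beta_R(k(R)-1)u(R).
\end{align*}
With $B$ and $Q$ referring to $F$, Proposition~\ref{pr:expansion} gives, up to the stated error,
\[
 \kappa(\cG_2)-\kappa(\cG_1)=(e-e^2)B+\big((2-3e)u-e^3u_0\big)\cdot Q=-\varepsilon B-W.
\]
The densities of $F$ differ from $\beta$ by $O(1/n)$, so Proposition~\ref{pr:ward} turns this into $-\varepsilon B/3$. By~\eqref{eq:stable}, it does not matter whether $B$ refers to $F$ or to $F_n(\beta)$.
\end{proof}

\subsection{Convergence and universality}

For a tame vector $\alpha$, set
\[
 \varepsilon_n=\mu V^{2/3}n^{-1/3},\qquad P_n^\alpha(\mu)=P_n\big((1+\varepsilon_n)\alpha\big).
\]

\begin{theorem}\label{th:limit}
For every tame $\alpha$, there is a continuous nonincreasing function $\Phi_\alpha$ on $\mathbb R$ such that
\[
 P_n^\alpha(\mu)=\Phi_\alpha(\mu)+\tO\big((1+\mu^2)n^{-1/3}\big),
\]
uniformly for $\alpha\in\mathcal A$, $\mu\le M$ and $\varepsilon_n\ge-1/2$.
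\end{theorem}

\begin{proof}
Let $\beta=(1+\varepsilon_{n+1})\alpha$. By Proposition~\ref{pr:size},
\[
 P_{n+1}^\alpha(\mu)-P_n(\beta)=-\tfrac13\varepsilon_{n+1}B+\tO\big((1+\mu^2)n^{-4/3}\big).
\]
By~\eqref{eq:russo}, the derivative of $P_n((1+\varepsilon)\alpha)$ in $\varepsilon$ is $-nB+\tO(1)$. Between $\varepsilon_n$ and $\varepsilon_{n+1}$, the expected number of constraints varies by $O(1)$, so~\eqref{eq:stable} shows that $B$ varies by $\tO(n^{-4/3})$. Moreover $n(\varepsilon_{n+1}-\varepsilon_n)=-\varepsilon_{n+1}/3+O(|\varepsilon_n|/n)$. Hence
\[
 P_n(\beta)-P_n^\alpha(\mu)=\tfrac13\varepsilon_{n+1}B+\tO\big((1+\mu^2)n^{-4/3}\big).
\]
Adding the two displays, we get $P_{n+1}^\alpha(\mu)-P_n^\alpha(\mu)=\tO((1+\mu^2)n^{-4/3})$, which is summable. The limit is continuous and nonincreasing, as a locally uniform limit of such functions.
\end{proof}

\begin{theorem}\label{th:universal}
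The function $\Phi_\alpha$ depends only on the invariants of $\alpha$, and we write it $\Phi(\mu;\lambda,\tau)$. It is nonincreasing in $\lambda$ and in $\tau$: if two tame vectors have invariants $\lambda\le\lambda'$ and $\tau\le\tau'$, then $\Phi(\mu;\lambda',\tau')\le\Phi(\mu;\lambda,\tau)$.
\end{theorem}

\begin{proof}
Let $\alpha$ and $\alpha'$ be tame, and merge their lists of relations. The vectors $\alpha_s=(1-s)\alpha+s\alpha'$ are tame, with $V_s=(1-s)V+sV'$. Their invariants are
\[
 (\lambda_s,\tau_s)=(\lambda,\tau)+\phi(s)\,(\lambda'-\lambda,\tau'-\tau),\qquad\phi(s)=sV'/V_s .
\]
Note that $\dot\phi=VV'/V_s^2$ lies between two positive constants.

Apply~\eqref{eq:russo} to $\beta_s=(1+\varepsilon_s)\alpha_s$, where $\varepsilon_s=\mu V_s^{2/3}n^{-1/3}$. We have $e(\dot\beta_s)=\frac23\varepsilon_s\dot V_s/V_s$. Since $u(\alpha_s)+u_0=V_s(1,\tau_s,\lambda_s)$, we also have
\[
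 u(\dot\beta_s)=\frac{\dot V_s}{V_s}\big(u(\beta_s)+u_0\big)+V_s(0,\dot\tau_s,\dot\lambda_s)+O(|\varepsilon_s|).
\]
The terms containing $\dot V_s$ add up to $-n(\dot V_s/V_s)(\frac23\varepsilon_sB+W)$. By Proposition~\ref{pr:ward}, this is an error term. What remains is
\begin{equation}\label{eq:path}
 \frac d{ds}P_n^{\alpha_s}(\mu)=-nV_s\dot\phi(s)\big((\lambda'-\lambda)Q_\ell+(\tau'-\tau)Q_t\big)+\tO\big((1+|\mu|)n^{-1/3}\big).
\end{equation}
As $Q_\ell$ and $Q_t$ are nonnegative, both claims follow by integrating over $s$ and letting $n\to\infty$.
\end{proof}

\begin{remark}\label{re:fixed}
The same limits hold when the number of constraints of each type is prescribed, and equals $(1+\varepsilon_n)\alpha_Rn+o(n^{2/3})$, or $0$ if $\alpha_R=0$. Indeed, for every $\delta>0$, such a formula can be placed with high probability between the Poisson formulae of parameters $\mu-\delta$ and $\mu+\delta$.
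\end{remark}

\subsection{Dependence on the invariants}

The function $\Phi_0=\Phi(\cdot\,;0,0)$ is the scaling function of 2-SAT. By~\cite[Theorem~1.1]{BBCKW}, a 2-SAT formula with $n+\mu n^{2/3}$ clauses is satisfiable with probability $1-\Theta(|\mu|^{-3})$ when $\mu$ is a large negative constant, and $\exp(-\Theta(\mu^3))$ when it is a large positive one. Hence
\begin{equation}\label{eq:bbckw}
 1-\Phi_0(\mu)=\Theta(|\mu|^{-3})\quad(\mu\to-\infty),\qquad\Phi_0(\mu)\to0\quad(\mu\to+\infty).
\end{equation}

\begin{theorem}\label{th:shape}
Let $\Phi$ and $\Phi'$ be the scaling functions of two tame vectors, with invariants $(\lambda,\tau)$ and $(\lambda',\tau')$.
\begin{enumerate}
\item The function $\Phi$ tends to $1$ at $-\infty$ and to $0$ at $+\infty$.
\item If $\lambda\le\lambda'$, $\tau\le\tau'$ and the two pairs differ, then $\Phi\ne\Phi'$.
\item If $\tau=\tau'$ and $\lambda\ne\lambda'$, then $\Phi(\mu)-\Phi'(\mu)=O(|\mu|^{-5})$ as $\mu\to-\infty$, but there is no increasing affine map $T$ such that $\Phi'=\Phi\circ T$.
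\item We have $0<\Phi(\mu)<1$ for every $\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Item 1.}
For $\mu$ large and negative, take $n=\lceil|\mu|^{100}\rceil$. The error terms in Theorem~\ref{th:limit} and in~\eqref{eq:path} are then $O(|\mu|^{-30})$. The formulae along the path are admissible with a gap of order $|\mu|n^{-1/3}$. By~\eqref{eq:Qgap}, $nQ_t=\tO(|\mu|^{-3/2})$ and $nQ_\ell=\tO(|\mu|^{-6})$. Integrating~\eqref{eq:path} gives $\Phi(\mu)-\Phi'(\mu)=O(|\mu|^{-1})$ in general, and $O(|\mu|^{-5})$ if $\tau=\tau'$.

Taking $\Phi'=\Phi_0$, we get the limit at $-\infty$ from~\eqref{eq:bbckw}. The limit at $+\infty$ follows from $\Phi\le\Phi_0$.

\smallskip\noindent\textbf{Item 2.}
Along the path $\alpha_s$, the scaling functions lie between $\Phi'$ and $\Phi$. By item~1, there is a constant $m_0$ such that they all decrease by at least $1/2$ on $[-m_0,m_0]$. By~\eqref{eq:russo},
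\begin{equation}\label{eq:dmu}
 \frac d{d\mu}P_n^{\alpha_s}(\mu)=-V_s^{2/3}n^{2/3}B+\tO(n^{-1/3}).
\end{equation}
So $\int_{-m_0}^{m_0}n^{2/3}B\,d\mu\ge c$ for every $s$. Furthermore,
\[
 Q_t\ge Q_\ell=\EE b^3+\tO(n^{-5/3}),\qquad\EE b^3\ge(\EE b^2)^{3/2}\ge B^{3/2}.
\]
Jensen's inequality gives $\int_{-m_0}^{m_0}nQ_\ell\,d\mu\ge c$. Integrating~\eqref{eq:path} over $s$ and $\mu$, we conclude that $\int_{-m_0}^{m_0}(\Phi-\Phi')\,d\mu>0$.

\smallskip\noindent\textbf{Item 3.}
The estimate was obtained in item~1. Suppose that $\Phi'=\Phi\circ T$. By item~2, $T$ is not the identity. So one of the maps $T$ and $T^{-1}$, say $U$, satisfies $U\mu\le\mu-c$ for all sufficiently negative $\mu$. The estimate gives $\Phi(U\mu)-\Phi(\mu)=O(|\mu|^{-5})$. Summing along the orbit of $\mu$ under $U$, we find $1-\Phi(\mu)=O(|\mu|^{-4})$. This contradicts $\Phi\le\Phi_0$ and~\eqref{eq:bbckw}.

\smallskip\noindent\textbf{Item 4.}
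The upper bound follows from $\Phi\le\Phi_0$ and~\eqref{eq:bbckw}. Suppose that $\Phi(\mu_1)=0$. By item~1 and~\eqref{eq:dmu}, for each large $n$ there is a bounded parameter $\mu\le\mu_1$ at which $B\ge cn^{-2/3}$. Call $F^{(n)}$ the corresponding formula. For every fixed $K\ge2$, Jensen's inequality shows that $G(F^{(n)})$ is at least of order $n^{2K/3}$.

Extend this formula $N=\lceil C_2n^{2/3}\rceil$ times, without pins. If $C_2$ is large, the densities of $F^{(n+N)}$ exceed those of parameter $\mu_1$. By Theorem~\ref{th:limit}, this formula is satisfiable with probability $\tO(n^{-1/3})$. By Proposition~\ref{pr:backbone},
\begin{equation}\label{eq:small}
 G(F^{(n+N)})=\tO(n^{2K/3-1/3}).
\end{equation}

The event defining $\xi$ requires a coincidence in the star, or a minimal conflict of size at least two among its variables. A minimal conflict of size at least three makes three variables active. So Lemma~\ref{le:active}, Proposition~\ref{pr:backbone} and Lemma~\ref{le:xi} give, for each formula of the sequence,
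\[
 \EE[\xi Z^K]\le C\,\EE[\chi_2Z^K]+\tO(n^{2K/3-1})\le C\,\EE[(I/b)Z^K]+\tO(n^{2K/3-1}).
\]
Add~\eqref{eq:H} to $\delta$ times~\eqref{eq:G}. Choose the constant $\delta>0$ so small that the terms in $b^2$ have a nonnegative sum. Then choose the constant $K$ so large that the term in $I/b$ absorbs the terms in $\xi$. The sequence $Y_m=H(F^{(m)})+\delta G(F^{(m)})$ satisfies
\[
 Y_{m+1}\ge(1-Cn^{-2/3})Y_m-\tO(n^{2K/3-1}).
\]
After $N$ steps, $Y_{n+N}$ is still at least of order $n^{2K/3}$. Since $H\le G$, this contradicts~\eqref{eq:small}.
\end{proof}

\section{Examples}\label{sec:examples}

Table~\ref{tab} lists the invariants of some tame ensembles, which we now check.

\begin{table}[ht]
\centering
\caption{\label{tab}Critical densities and invariants.}
\begin{tabular}{llccc}
\toprule
Constraints & Densities $\alpha$ & $V$ & $\lambda$ & $\tau$\\
\midrule
2-clauses & $1$ & $1$ & $0$ & $0$\\
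2-clauses and 4-clauses & $(1,1)$ & $1$ & $0$ & $0$\\
2-clauses and 3-clauses, $p<2/5$ & $(1,\,p/(1-p))$ & $1$ & $p/(1-p)$ & $0$\\
1-in-3 & $1/3$ & $2$ & $1/6$ & $1/6$\\
1-in-$k$, $k\ge4$ & $1/\binom k2$ & $k-1$ & $0$ & $\frac{k-2}{3(k-1)}$\\
\bottomrule
\end{tabular}
\end{table}

For a mixture of clauses, with density $\alpha_j$ of clauses of size $j$, we have $\Gamma_\alpha(b)=\sum_jj\alpha_jb^{j-1}$. This is to be compared with
\[
 -\log(1-2b)=2b+2b^2+\tfrac83b^3+\cdots .
\]
With $\alpha_2=1$ and $\alpha_3=p/(1-p)$, the vector is tame exactly when $p<2/5$.

\begin{corollary}
Let $0\le p<2/5$. A random $(2+p)$-SAT formula with $\lfloor(n+\mu n^{2/3})/(1-p)\rfloor$ clauses is satisfiable with probability tending to $\Phi(\mu;p/(1-p),0)\in(0,1)$. No two of these functions of $\mu$ are related by an affine change of variable.
\end{corollary}

Ravelomanana~\cite[Theorem~3.1]{Rav} proves that $1-\Phi_0(\mu)\sim1/(16|\mu|^3)$ as $\mu\to-\infty$. By item~3 of Theorem~\ref{th:shape}, this equivalent holds for every $p<2/5$. The 3-clauses thus affect neither the threshold, nor the exponent, nor the leading term of the left tail, and yet they change the curve.

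The vector $\alpha_2=\alpha_4=1$ is also tame, because $4b^3\le2b^2$ for $b\le1/2$. Its scaling function is $\Phi_0$. The Airy series of~\cite{Rav} therefore describes an NP-complete problem as well, with the value $0.9062\ldots$ at the center of the window predicted in~\cite{DPR}.

The 1-in-$k$ relation is flexible for $k\ge3$. Its prime implicates are the clauses $\bar x_i\lor\bar x_j$ and $x_1\lor\dots\lor x_k$. Hence $e=\binom k2$, $f=k\binom{k-1}2$ and $t=\binom k3$, while $\ell$ is $1$ for $k=3$ and $0$ otherwise. A value of one coordinate is excluded when another coordinate is $1$ or when all the others are $0$. At density $1/\binom k2$, this gives
\[
 \Gamma_\alpha(b)=\frac2{k-1}\Big(1-(1-b)^{k-1}+b^{k-1}\Big)\le2b,
\]
so the vector is tame.

\begin{corollary}
Let $k\ge3$. A random 1-in-$k$ SAT formula with $\big\lfloor\big(n+\mu(k-1)^{2/3}n^{2/3}\big)/\binom k2\big\rfloor$ constraints is satisfiable with probability tending to $\Phi(\mu;\lambda,\tau)\in(0,1)$, where $\lambda$ and $\tau$ are given in Table~\ref{tab}. These functions all differ from $\Phi_0$, and are pairwise distinct for $k\ge4$.
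\end{corollary}

\section{Conclusion}

The scaling function of 2-SAT is one member of a two-parameter family, which governs every tame Boolean CSP whatever its worst-case complexity. The two parameters arise because only three kinds of patterns on three literals contribute at order $1/n$, and the weight of one of them can be absorbed by rescaling $\mu$.

Two questions remain open here. The first is to compute $\Phi$ beyond the case $\lambda=\tau=0$. When $\lambda=0$ and the constraints are conjunctions of 2-clauses, the generating functions of~\cite{DPR} are a natural starting point. The second is to weaken tameness, which we only know to be sufficient. The proof of Theorem~\ref{th:limit} uses it solely through Proposition~\ref{pr:backbone}. That theorem therefore extends to any range of $p\ge2/5$ in which the same bound on the backbone can be established.

\end{document}
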